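# Splash singularities from every initial domain for viscous and viscoelastic fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known splash singularities of viscous free-surface flow start from specially built domains that almost touch themselves. We remove this restriction for Oldroyd-B and Navier–Stokes fluids in dimensions $d=2,3$, with or without surface tension. On any bounded smooth domain, any smooth compatible velocity can be perturbed near any boundary point so that the free surface touches itself at exactly one point in arbitrarily short time. The perturbation is arbitrarily small in $L^r$ for any given $r<d$. In three dimensions, splash data are therefore dense in the energy space.

## 1. Introduction

Let $d\in\{2,3\}$, $\nu>0$ and $\mu,\kappa,\sigma\ge0$. On a domain $\Omega(t)$ moving with the fluid, consider

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u=\operatorname{div}\mathsf T,\qquad \operatorname{div}u=0,\\
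&\mathsf T=-pI+\nu(\nabla u+\nabla u^T)+\mu(\mathsf C-I),\\
&\partial_t\mathsf C+u\cdot\nabla\mathsf C-\nabla u\,\mathsf C-\mathsf C\nabla u^T=-\kappa(\mathsf C-I),\\
&\mathsf T\mathbf n=\sigma\mathcal H\mathbf n\quad\text{on }\partial\Omega(t).
\end{aligned}\tag{1.1}
$$

Here $\mathbf n$ is the outward normal and $\mathcal H$ is the sum of the principal curvatures, negative on spheres. For $\mu=0$ this is the Navier–Stokes system. For $\kappa=\sigma=0$ and $\mathsf C=FF^T$ it is the infinite-Weissenberg model of Di Iorio, Marcati and Spirito [6].

### Previous results

A *splash* is a self-contact of a free surface that remains locally smooth. The notion is due to Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [3]. For (1.1), splashes are known in the following cases.

- Navier–Stokes with $\sigma=0$: by the same authors for $d=2$ [4], and by Coutand and Shkoller for $d=2,3$ [5].
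- Oldroyd-B with $\sigma=0$ and $d=2$: by Di Iorio, Marcati and Spirito, for $\kappa=0$ [6] and $\kappa>0$ [7].
- The case $\kappa=\sigma=0$, $d=3$: by Zhang, Hao and Fu [16].
- Navier–Stokes with $\sigma>0$ and $d\ge2$, in bounded or exterior domains: by Giga and Gu [10].

In all these works the initial domain is part of the construction. It is chosen so close to self-contact that a small deformation closes the gap. None of them produces a splash from a prescribed domain, such as a ball.

### The result

Let $\Omega=\Omega(0)$ have outward normal $N$, and let $X$ be the flow map. Put $v=\partial_tX$, $q=p\circ X$ and

$$A=\operatorname{cof}\nabla X,\qquad \mathbb D_Aw=\nabla w\,A^T+A\nabla w^T,$$

$$P=\nu(\mathbb D_Av)A+\mu(\nabla X\,\mathsf B-A),\qquad \mathsf B=e^{-\kappa t}\mathsf C_0+\kappa\int_0^te^{-\kappa(t-t')}A^TA\,dt'.$$

Then $\mathsf C\circ X=\nabla X\,\mathsf B\,\nabla X^T$, and (1.1) becomes

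$$
\begin{aligned}
&\mathcal F(X,q):=\partial_t^2X+A\nabla q-\operatorname{Div}P=0,\quad \det\nabla X=1&&\text{in }\Omega,\\
&\mathcal B(X,q):=PN-(q+\sigma\mathcal H(X))AN=0&&\text{on }\partial\Omega,
\end{aligned}\tag{1.2}
$$

with $X(0)=\mathrm{id}$ and $v(0)=u_0$. Here $\operatorname{Div}$ acts on rows, and $\mathcal H(X)=\mathfrak g^{ij}\,\mathbf n\cdot\partial_i\partial_jX$ in boundary coordinates, where $\mathfrak g$ is the induced metric. System (1.2) makes sense even if $X(t)$ is not injective. It is equivalent to (1.1) while $X(t)$ is injective on $\overline\Omega$.

Let $K^m=L^2_tH^m_x\cap H^{m/2}_tL^2_x$. A *strong solution* has $v\in K^4$, $\nabla q\in K^2$ and $q|_{\partial\Omega}\in K^{5/2}$. In particular $X\in C_tC^2_x\cap C^1_tC^1_x$, so $u$, $\nabla u$, $\mathsf C$ and the curvature are bounded.

A velocity $u_0$ is *compatible* if it is smooth on $\overline\Omega$, divergence free, and $[\nu(\nabla u_0+\nabla u_0^T)+\mu\mathsf C_0]N$ is parallel to $N$ on $\partial\Omega$.

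**Theorem 1.** *Let $\Omega\subset\mathbb R^d$ be any bounded smooth domain, $\mathsf C_0$ any smooth symmetric tensor field on $\overline\Omega$, and $u_*$ any compatible velocity. Let $x_0\in\partial\Omega$, $1\le r<d$ and $\varepsilon>0$. There is a compatible $u_0$ with*

$$\operatorname{supp}(u_0-u_*)\subset B(x_0,\varepsilon),\qquad \|u_0-u_*\|_{L^r(\Omega)}<\varepsilon,$$

*for which the following hold with some $0<T_*<T<\varepsilon$.*

1. *System (1.2) has a unique strong solution on $[0,T]$. The restrictions of $X(t)$ to $\Omega$ and to $\partial\Omega$ are $C^\infty$ immersions.*
2. *For $t<T_*$, the map $X(t)$ is injective on $\overline\Omega$.*
3. *The map $X(T_*)$ identifies exactly one pair of distinct points. Both lie on $\partial\Omega$, and their image lies in $B(x_0,\varepsilon)$. At the contact point, the gap between the two sheets has positive definite Hessian and negative time derivative.*
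4. *For $t$ slightly larger than $T_*$, the map $X(t)$ is not injective in $\Omega$. Thus (1.1) has no strong continuation past $T_*$.*

*Properties 1–4 also hold for all compatible velocities in a $C^\infty$-neighbourhood of $u_0$.*

**Corollary 2.** *Fix $\Omega$, $\mathsf C_0$ and $1\le r<d$. The compatible velocities that produce a splash contain a relatively $C^\infty$-open set that is dense in $\{u\in L^r(\Omega):\operatorname{div}u=0\}$.*

For example, a round three-dimensional drop at rest can be made to splash with arbitrarily little kinetic energy, whatever its viscosity, elasticity and surface tension. To our knowledge, the arbitrary initial domain, the localization and the density are all new, even for Navier–Stokes. We make no claim at the scaling-critical exponent $r=d$, and we do not treat the exterior domains or the dimensions $d\ge4$ covered in [10].

### Method

We write down a pressureless Euler flow that takes a *flat* surface to a splash (§2). We add boundary layers to obtain a compactly supported approximate viscous flow at high Reynolds number (§4). We then shrink this flow and place it at $x_0$ (§5). An exact solution is supplied by a stability theorem that allows deformations of order one and is uniform under dilation of the domain (§3).

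Continuing a solution through self-contact is the strategy of [4, 5, 6]. Pressureless flows with nilpotent velocity gradient are classical; see [8, §6]. Our boundary layers are of the weak type studied in [11, 13]. The inviscid limit theorem of [13] does not apply here, since our Euler flow fails the strict Taylor sign condition.

Throughout, $\chi$ is a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We use the Piola identity $\operatorname{Div}A=0$ and its consequence

$$\det(\nabla X+\nabla\xi)-\det\nabla X=\operatorname{div}\int_0^1\operatorname{cof}(\nabla X+\theta\nabla\xi)^T\xi\,d\theta.\tag{1.3}$$

## 2. An explicit splash from a flat surface

On $\mathbb H=\{x_2>0\}$ put $y=1+x_2$ and $s=x_1/y$. Let

$$\varphi(s)=\tfrac s2e^{1-s^2},\qquad Q(s)=\varphi(s)/s-\varphi'(s)=s^2e^{1-s^2}.$$

Let $b=e^{-x_3^2}$ if $d=3$. If $d=2$, let $b=1$ and omit $x_3$ everywhere. With $\nabla^\perp=(-\partial_2,\partial_1,0)$, define

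$$V=\nabla^\perp\big(y\varphi(s)\big)=(-sQ(s),\varphi'(s),0),\qquad X^0(t,x)=x+t\,bV.$$

The gradient of $V$ in $(x_1,x_2)$ is $y^{-1}\varphi''(s)\,(s,1)\otimes(1,-s)$, which is nilpotent. Hence $\det\nabla X^0=1$. Also $\partial_t^2X^0=0$.

**Lemma 3.** *For $0\le t\le1$, two distinct points of $\partial\mathbb H$ have the same image under $X^0(t)$ exactly when $t=1$ and the points are $\pm e_1$.*

*For $t$ near $1$, the boundary near $\pm e_1$ is mapped to graphs $x_1=f^\pm(t,x_2,x_3)$. The fluid lies on the sides $x_1>f^+$ and $x_1<f^-$. At the contact, $f^+-f^-$ has a nondegenerate spatial minimum $0$ and time derivative $-2$.*

*Proof.* On $\partial\mathbb H$ we have $s=x_1$ and

$$X^0=\big(s(1-tbQ(s)),\ tb\varphi'(s),\ x_3\big).$$

Suppose that two points with parameters $s'<s$ have the same image. Then they have the same $x_3$, $t>0$, $\varphi'(s)=\varphi'(s')=:c$, and

$$\frac1{tb}=\frac{\varphi(s)-\varphi(s')}{s-s'}-c.$$

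The function $\varphi'$ is even, and on $[0,\infty)$ it first decreases and then increases. If $ss'\ge0$, then $\varphi'\le c$ on $[s',s]$, so the right side is nonpositive. This is impossible.

If $s'<0<s$, the right side is the weighted average $(sQ(s)+|s'|Q(s'))/(s+|s'|)$. It is at most $1$, with equality only for $s=1=-s'$. Since $tb\le1$, the first assertion follows.

Since $\varphi''(\pm1)=\mp1$, the two sheets are graphs, and $f^-=-f^+$ by symmetry. At $(s,x_3)=(1,0)$ the function $s(1-bQ)$ has a nondegenerate minimum $0$, and $\partial_tX^0_1=-1$. Finally $\partial_2X_1^0(1,\pm e_1)=\pm1$, which identifies the fluid sides. ∎

## 3. Stability on large domains

Normalize $\nu=1$ and $x_0=0$. The change of variables

$$(t,x,X,q)\mapsto(t/\ell^2,\ x/\ell,\ X/\ell,\ \ell^2q)$$

gives (1.2) on $D=\Omega/\ell$, with parameters $(1,\ell^2\mu,\ell^2\kappa,\ell\sigma)$ and initial tensor $\mathsf C_0(\ell x)$. We consider these problems for $0\le t\le2$ along a sequence $\ell_n\to0$, and write $\Gamma=\partial D$.

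Write $f_n=O_H(\delta_n)$ if $\sup_t\|\partial_t^jf_n\|_{H^m}\le C_{j,m}\delta_n$ for all $j,m$. Define $O_C$ in the same way with $C^m$ norms.

An *approximate solution of accuracy $\delta_n\to0$* is a sequence of smooth pairs $(X_n,q_n)$ with $X_n(0)=\mathrm{id}$ and

$$
\begin{gathered}
\nabla X_n,\ \nabla q_n,\ q_n|_\Gamma=O_C(1),\qquad \mathcal F(X_n,q_n),\ \mathcal B(X_n,q_n)=O_H(\delta_n),\\
\det\nabla X_n-1=\operatorname{div}G_n,\qquad G_n=O_H(\delta_n).
\end{gathered}
$$

By (1.3), this property is preserved on adding a pair $(\xi,\pi)$ with $\xi(0)=0$ and $\xi,\nabla\pi,\pi|_\Gamma=O_H(\delta_n)$.

**Proposition 4.** *Let $(X_n,q_n)$ be an approximate solution of accuracy $\delta_n$ whose initial velocity is compatible. For large $n$ there is a unique strong solution $X$ on $[0,2]$ with that initial velocity, and*

$$\|\partial_t(X-X_n)\|_{K^4}\le C\delta_n.$$

*The restrictions of $X(t)$ to $D$ and to $\Gamma$ are smooth.*

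In the rest of this section, $\sigma$ denotes the rescaled coefficient, which tends to zero. Constants are independent of $n$.

### 3.1. Preliminaries

Cover $D$ by patches of a fixed small size, with bounded overlap and uniformly smooth charts. Choose them so that $X_n(t)$ is a diffeomorphism on each, with uniform bounds. The usual Sobolev, trace, interpolation and product estimates, including those for $K^m$ [2, 12], then hold uniformly in $n$.

Let $\dot H^{-1}$ be the dual of $H_0^1(D)$ with the norm $\|\nabla\phi\|_{L^2}$. Thus $\|\operatorname{div}G\|_{\dot H^{-1}}\le\|G\|_{L^2}$. Let $A=\operatorname{cof}\nabla X_n$. If $\operatorname{div}(A^TA\nabla\phi)=g$ and $\phi|_\Gamma=0$, then

$$\|\nabla\phi\|_{L^2}\lesssim\|g\|_{\dot H^{-1}},\qquad \|\nabla\phi\|_{H^{j+1}}\lesssim\|g\|_{H^j}+\|g\|_{\dot H^{-1}}.\tag{3.1}$$

The first bound is the energy estimate. The second follows by summing local elliptic estimates, after subtracting the mean of $\phi$ on interior patches.

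We first remove the residuals at $t=0$. Solve

$$\Delta\pi_0=\operatorname{div}\big(\partial_t^2G_n(0)-\mathcal F(0)\big),\qquad \pi_0|_\Gamma=\mathcal B(0)\cdot N,$$

and set

$$\bar X=X_n-\tfrac12t^2\big(\mathcal F(0)+\nabla\pi_0\big),\qquad \bar q=q_n+\pi_0.$$

By (3.1), applied after lifting the boundary value, this is an approximate solution of the same accuracy. Compatibility says that $\mathcal B(0)$ is normal and that the initial velocity is divergence free. Hence $(\bar X,\bar q)$ satisfies

$$\mathcal F=0,\quad\mathcal B=0,\quad \partial_t\det\nabla\bar X=\partial_t^2\det\nabla\bar X=0\qquad\text{at }t=0.\tag{3.2}$$

### 3.2. The linear estimate

We work on $I_\tau=(-1,\tau)$, $0<\tau\le2$, with functions that vanish for $t<0$. Put

$$
\begin{aligned}
\mathcal Z_0&=L^2H^1\cap H^1\dot H^{-1},&\mathcal Z_2&=L^2H^3\cap H^1H^1\cap H^2\dot H^{-1},\\
\mathcal W_0&=L^2H^{-1/2}(\Gamma),&\mathcal W_2&=L^2H^{3/2}(\Gamma)\cap H^1H^{-1/2}(\Gamma).
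\end{aligned}
$$

The unknown $\mathbf w=(w,\pi,k)$ consists of perturbations of the velocity, pressure and curvature. For $j=0,2$ define

$$
\begin{aligned}
\|\mathbf w\|_{\mathbb E_j}&=\|w\|_{K^{j+2}}+\|\nabla\pi\|_{K^j}+\|(\pi,\sigma k)\|_{K^{j+1/2}(\Gamma)}+\|\partial_tk\|_{\mathcal W_j},\\
\|(f,g,\beta,\gamma)\|_{\mathbb F_j}&=\|f\|_{K^j}+\|g\|_{\mathcal Z_j}+\|\beta\|_{K^{j+1/2}(\Gamma)}+\|\gamma\|_{\mathcal W_j}.
\end{aligned}
$$

Now let $A=\operatorname{cof}\nabla\bar X$. Let $\Lambda=\mathcal H'(\bar X)$, a tangential operator with principal part $\mathfrak g^{ij}\mathbf n\cdot\partial_i\partial_j$. Define $L\mathbf w=(f,g,\beta,\gamma)$ by

$$
\begin{aligned}
f&=\partial_tw+A\nabla\pi-\operatorname{Div}((\mathbb D_Aw)A),& g&=A:\nabla w,\\
\beta&=\big(\mathbb D_Aw-(\pi+\sigma k)I\big)AN,&\gamma&=\partial_tk-\Lambda w.
\end{aligned}
$$

**Lemma 5.** *For large $n$ and $j=0,2$, we have $\|\mathbf w\|_{\mathbb E_j}\lesssim\|L\mathbf w\|_{\mathbb F_j}$, uniformly in $\tau$.*

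*Proof.* **(a) Spatial derivatives.** We claim that, for $\mathbf w\in\mathbb E_0$ and $j=0,1,2$,

$$
\begin{aligned}
&\|w\|_{L^2H^{j+2}}+\|\nabla\pi\|_{L^2H^j}+\|(\pi,\sigma k)\|_{L^2H^{j+1/2}(\Gamma)}\\
&\quad\lesssim\|f-\partial_tw\|_{L^2H^j}+\|g\|_{L^2H^{j+1}}+\|\beta\|_{L^2H^{j+1/2}}+\|\gamma\|_{L^2H^{j-1/2}}+\|w\|_{L^2H^1}.
\end{aligned}\tag{3.3}
$$

The claim includes that the left side is finite whenever the right side is.

Regard $f-\partial_tw$ as a given force. On each patch, in the coordinates $\bar X(t)$, the interior equations form a stationary Stokes system with viscosity $\det\nabla\bar X=1+O_C(\delta_n)$. Korn's inequality and the local interior and Dirichlet estimates for the Stokes system [9, Ch. IV] therefore apply uniformly.

On each patch, Nečas' inequality bounds the $L^2$ norm of $\pi$ minus its mean by the local norms $\|f-\partial_tw\|_{L^2}+\|w\|_{H^1}$. This suffices on interior patches.

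On a boundary patch with cutoff $\psi$, testing the equation with $\psi AN$ (extended smoothly inside) also bounds the mean of $\pi$. The extra cost is the local $H^{-1/2}$ norm of $\beta+\sigma kAN$. After summation over patches the $k$ term can be absorbed, because $\sigma$ is small and

$$\sigma\|k\|_{L^2H^{-1/2}}\lesssim\sigma\big(\|w\|_{L^2H^2}+\|\gamma\|_{\mathcal W_0}\big).$$

Flatten the boundary patch by a volume-preserving map, which preserves the form of the equations. Put $(w',\pi',k')=\psi\mathbf w$ and $\Delta'=\partial_i\mathfrak g^{ij}\partial_j$, with tangential indices and with $\mathfrak g$ extended constantly in the normal variable. The localized triple solves the stationary system with data $f',g',\beta'$, and

$$\partial_tk'-\mathbf n\cdot\Delta'w'=\gamma'.$$

Set

$$
\begin{aligned}
S'&=\|w'\|_{H^2}+\|\pi'\|_{H^1}+\sigma\|k'\|_{H^{1/2}},\\
R'&=\|f'\|_{L^2}+\|g'\|_{H^1}+\|\beta'\|_{H^{1/2}}+\|\gamma'\|_{H^{-1/2}}+\|w'\|_{H^1}+\|\pi'\|_{L^2}.
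\end{aligned}
$$

Assume first that the triple is smooth, and test with $-\Delta'w'$. After a tangential integration by parts, the pressure term is bounded by $C\|\pi'\|_{H^1}(\|g'\|_{H^1}+\|w'\|_{H^1})$. The capillary term on the right side is $-\sigma\int_\Gamma|AN|k'(\partial_tk'-\gamma')$. Therefore

$$c\|\mathbb D_A\nabla_{\tan}w'\|_{L^2}^2+\frac\sigma2\frac d{dt}\int_\Gamma|AN|k'^2\le C\sigma\int_\Gamma k'^2+CS'R'.$$

The Gronwall, Korn and trace inequalities give

$$\|w'\|^2_{L^2H^{3/2}(\Gamma)}\lesssim\int S'R'\,dt.$$

The Dirichlet estimate and the stress condition give $S'\lesssim\|w'\|_{H^{3/2}(\Gamma)}+R'$. Hence $\|S'\|_{L^2_t}\lesssim\|R'\|_{L^2_t}$, and this extends to nonsmooth triples by density. Summing squares over the patches proves (3.3) for $j=0$.

For $j=1,2$, apply the same local inequality to tangential difference quotients of order $j$. The commutators are controlled by the left side of (3.3) at level $j-1$. This bounds $w|_\Gamma$ in $L^2H^{j+3/2}$ and $\sigma k$ in $L^2H^{j+1/2}$. The higher-order Stokes estimates complete the proof of (3.3).

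**(b) The estimate in $\mathbb E_0$.** By density, assume that $\mathbf w$ is smooth. Let $\phi$ solve the problem in (3.1). That estimate and its time derivative give $\|A\nabla\phi\|_{K^2}\lesssim\|g\|_{\mathcal Z_0}$. Subtracting $A\nabla\phi$ from $w$, we may assume $g=0$.

Put $S=\|\mathbf w\|_{\mathbb E_0}$ and $R=\|L\mathbf w\|_{\mathbb F_0}+\|w\|_{L^2H^1}$. Interpolation between $L^2H^{1/2}$ and $H^1H^{-1/2}$ gives

$$\sigma\|k\|_{H^{1/2}L^2}\lesssim\sigma^{1/2}S.$$

By (3.3) and the two boundary equations, $S\lesssim R+\|\partial_tw\|_{L^2L^2}$ for small $\sigma$.

Test the momentum equation with $\partial_tw$ and integrate in time. The terms are as follows.

- The viscous term is $\frac14\|\mathbb D_Aw(\tau)\|_{L^2}^2+O(SR)$.
- Since $A:\nabla\partial_tw=-\operatorname{div}(\partial_tA^Tw)$, the pressure term is $O(SR)$ after integration by parts.
- The boundary term is at most $C\|\beta+\sigma kAN\|_{H^{1/4}L^2}\|w\|_{H^{3/4}L^2(\Gamma)}\lesssim SR+\sigma^{1/2}S^2$.

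Thus $\|\partial_tw\|^2_{L^2L^2}\lesssim SR+\sigma^{1/2}S^2$, and so $S\lesssim R$. Since $\|w(t)\|_{H^1}\lesssim\|\mathbf w\|_{\mathbb E_0(I_t)}$, Gronwall's inequality removes the term $\|w\|_{L^2H^1}$.

**(c) The estimate in $\mathbb E_2$.** The commutator $[\partial_t,L]$ is bounded from $\mathbb E_0$ to $\mathbb F_0$. For its second component, use $\partial_tA:\nabla w=\operatorname{div}(\partial_tA^Tw)$. Apply (b) to $\mathbf w$ and to $\partial_t\mathbf w$, and then use (3.3) with $j=2$. ∎

We also use the classical maximal regularity theorem for the Stokes system on a fixed bounded smooth domain. See [15] for $\sigma=0$ and [14] for $\sigma>0$. We need no control of its constants.

> Let $f\in K^0$, $g\in\mathcal Z_0$, $\beta\in K^{1/2}(\Gamma)$ and $\gamma_1\in L^2H^{3/2}(\Gamma)$. The problem
> $$\partial_tw-\operatorname{Div}(\mathbb D_Iw-\pi I)=f,\qquad\operatorname{div}w=g,$$
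> $$(\mathbb D_Iw-\pi I)N-\sigma((\Delta_\Gamma-1)\zeta)N=\beta,\qquad\partial_t\zeta-w\cdot N=\gamma_1,$$
> with zero initial data, has a solution with $w\in K^2$, $\pi\in L^2H^1$, $\zeta\in H^1H^{3/2}$ and $\sigma\zeta\in L^2H^{5/2}$.

Let $L_0$ be the operator $L$ with $A=I$ and $\Lambda w=(\Delta_\Gamma-1)(w\cdot N)$. Taking $k=(\Delta_\Gamma-1)\zeta$ shows that $L_0:\mathbb E_0\to\mathbb F_0$ is onto. The regularity of $\pi|_\Gamma$ comes from the stress condition.

The map $L_0:\mathbb E_2\to\mathbb F_2$ is also onto. To see this, solve with the time derivative of the data, integrate in time, and apply (3.3).

### 3.3. Proof of Proposition 4

Given $\mathbf w\in\mathbb E_2$, put $\xi=\int_0^tw$, $X=\bar X+\xi$ and $q=\bar q+\pi$. With $A$ and $P$ now computed from $X$, define

$$\mathcal N(\mathbf w)=\Big(\mathcal F(X,q),\ \ \partial_t\det\nabla X,\ \ PN-(q+\sigma\mathcal H(\bar X)+\sigma k)AN,\ \ \partial_t\big[k-\mathcal H(X)+\mathcal H(\bar X)\big]\Big).$$

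Zeros of $\mathcal N$ are strong solutions. By (3.2), the extension of $\mathcal N(0)$ by zero to $t<0$ satisfies $\|\mathcal N(0)\|_{\mathbb F_2}\lesssim\delta_n$.

**Nonlinear estimates.** The map $\mathcal N$ is smooth from a fixed ball of $\mathbb E_2$ to $\mathbb F_2$, with uniformly bounded second derivative. There are three points to check.

First, since $d\le3$, the spaces $K^3$ and $K^{5/2}(\Gamma)$ are algebras, and $K^3\cdot K^2\subset K^2$. The increment of $P$ is a polynomial in $\nabla\xi,\nabla w\in K^3$ and in time integrals of such polynomials. It has $O_C(1)$ coefficients and no constant term. This handles the first three components, apart from the $H^2\dot H^{-1}$ norm.

Second, the Piola identity and the symmetry of the Hessian of $\det$ give

$$\partial_t(\det\nabla X-\det\nabla\bar X)=\operatorname{div}\Big(A^Tw+\int_0^1\big(\operatorname{cof}'(\nabla\bar X+\theta\nabla\xi)[\nabla\partial_t\bar X]\big)^T\xi\,d\theta\Big).$$

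The field on the right is a bounded polynomial map of $w\in K^4$ into $H^2L^2$. Indeed, $w$ and $\nabla w$ are bounded, and $\partial_t^2w,\nabla\partial_tw\in L^2L^2$.

Third, on $\Gamma$ the first tangential derivatives of $\xi$ lie in the algebra $H^1H^{5/2}\cap H^2H^{1/2}$. The second derivatives lie in $H^1H^{3/2}\cap H^2H^{-1/2}$, on which that algebra acts by multiplication. The curvature is linear in the second derivatives, with coefficients analytic in the first. This handles the last component.

**Existence.** We have $\mathcal N'(0)=L+L_1$, where $L_1$ involves only $\xi$. The estimates just listed give

$$\|L_1\mathbf w\|^2_{\mathbb F_2(I_\tau)}\lesssim\|\xi\|^2_{K^4(I_\tau)}\lesssim\int_0^\tau\|\mathbf w\|^2_{\mathbb E_2(I_t)}\,dt.$$

By Lemma 5 and Gronwall's inequality, $L+\theta L_1$ is bounded below, uniformly for $0\le\theta\le1$.

Lemma 5 remains valid if $\bar X(t)$ is replaced by $\bar X(\theta t)$, or if the lower-order terms of $\Lambda$ are changed within a bounded family. These deformations connect $L$ to $L_0$. By the method of continuity, $\mathcal N'(0)$ is an isomorphism with uniformly bounded inverse.

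The inverse function theorem now gives a zero with $\|\mathbf w\|_{\mathbb E_2}\lesssim\delta_n$. On every $I_\tau$ it is the only zero in a ball of fixed radius.

**Uniqueness.** Take any strong solution with the same data, and let $(w,\pi,k)$ be its difference from $(\partial_t\bar X,\bar q,\mathcal H(\bar X))$. By (3.2),

$$\partial_tw(0)+\nabla\pi(0)=0,\qquad\operatorname{div}\partial_tw(0)=0,\qquad\pi(0)|_\Gamma=0.$$

Hence $\pi(0)=0$ and $\partial_tw(0)=0$. The stress condition gives $\sigma k\in K^{5/2}(\Gamma)$. So the difference is a zero of $\mathcal N$ in $\mathbb E_2$. Its norm on $I_\tau$ is continuous in $\tau$ and tends to zero as $\tau\to0$. While it lies in the uniqueness ball its norm is $O(\delta_n)$, so it cannot leave that ball.

**Smoothness.** We use Angenent's parameter trick [1]. Compose the flows of finitely many smooth vector fields that are tangent to $\Gamma$, span its tangent spaces, and span $\mathbb R^d$ at interior points. This gives a family of diffeomorphisms $\Phi_\alpha$ of $\overline D$ with $\Phi_0=\mathrm{id}$.

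The map $(\alpha,\mathbf w)\mapsto\mathcal N(\mathbf w\circ\Phi_\alpha^{-1})\circ\Phi_\alpha$ is smooth, since $\alpha$ enters only through smooth coefficients. By the implicit function theorem and local uniqueness, $\alpha\mapsto\mathbf w\circ\Phi_\alpha$ is smooth into $\mathbb E_2$ when $\mathbf w$ is our solution. Evaluating at points shows that $X(t)$ is smooth in $D$ and along $\Gamma$. ∎

## 4. An approximate solution on the half-space

The definition of an approximate solution also makes sense on $\mathbb H$.

**Proposition 6.** *Let $h_n\to0$. For $\nu=1$ and $\mu=\sigma=0$, there is an approximate solution $(x+\hat Y_n,\hat q_n)$ on $\mathbb H$, of accuracy $h_n^2$, with the following properties.*

- *The functions $\hat Y_n$, $\hat q_n$ and the potential $\hat G_n$ have compact support in $[0,2]\times\overline{\mathbb H}$.*
- *The functions $h_n\hat Y_n(t,x/h_n)$ are uniformly bounded. Their restrictions to $[0,2]\times\partial\mathbb H$ converge uniformly to $tbV$, with all derivatives.*

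We first work with viscosity $\nu=h^2$, for $0\le h\le h_0$ with $h_0$ small, and rescale at the end. There is also a large cutoff parameter $\lambda$. **All bounds in §§4.1–4.2 are uniform in $\lambda$.**

### 4.1. The far field

Let $S^{-j}$ be the class of smooth functions $f(h,t,x)$ such that, for all $\alpha,\alpha',m$,

$$|\partial_{h,t,x_3}^{\alpha}\partial_{x_1,x_2}^{\alpha'}f|\le C_{\alpha,\alpha',m}\,y^{-j-|\alpha'|}(1+|s|+|x_3|)^{-m}.$$

Call $C^\infty([0,h_0]\times[0,2];H^\infty(\mathbb H))$ the *interior class*. It contains $S^{-2}$.

If $d=3$, then also $S^{-2}\subset L^{6/5}\subset\dot H^{-1}$. Solving a Dirichlet problem then writes each element of $S^{-2}$ as the divergence of a field in the interior class.

Cut off $V$ logarithmically:

$$U=\nabla^\perp\big(\chi(\lambda^{-1}\log y)\,y\varphi(s)\big).$$

Then $U=V$ near $\partial\mathbb H$, and $bU\in S^0$. Let $g_\lambda$ be the Jacobian determinant of $U$ in $(x_1,x_2)$. Since that of $V$ vanishes, $g_\lambda$ is a sum of terms that each contain a derivative of the cutoff. Hence $\lambda bg_\lambda\in S^{-2}$, and $g_\lambda$ is supported in $e^\lambda\le y\le e^{2\lambda}$. It follows that

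$$\iint y^2|\partial^\alpha g_\lambda|^2\,dx_1dx_2\lesssim\lambda^{-2}\int_{e^\lambda}^{e^{2\lambda}}\frac{dy}y=\lambda^{-1}.$$

Let $a=\int_0^te^{h^2t'\partial_3^2}b\,dt'$, so that $a=t$ if $d=2$. Hardy's inequality gives

$$\det\nabla(x+aU)-1=\operatorname{div}G^{\rm cut},\qquad G^{\rm cut}=-a^2e_2\int_{x_2}^\infty g_\lambda=O_H(\lambda^{-1/2}).\tag{4.1}$$

We next find $Z\in S^{-1}$, vanishing at $t=0$, such that $X^1=x+aU+h^2Z$ satisfies

$$\mathcal F(X^1,0)\in h^2S^{-2},\qquad\det\nabla X^1-1-\operatorname{div}G^{\rm cut}\in h^2S^{-2}.\tag{4.2}$$

If $d=2$, take $Z=0$. The second expression then vanishes.

If $d=3$, consider $X=x+Y$ with $Y\in S^0$, $Y_3=0$ and $J=\det\nabla X\in1+S^{-2}$, $J\ge\frac12$. Put $\nabla_i^A=A_{ij}\partial_j$. Then

$$\nabla_l^Av_l=\partial_tJ,\qquad[\nabla_l^A,\nabla_i^A]=J^{-1}\big((\nabla_l^AJ)\nabla_i^A-(\nabla_i^AJ)\nabla_l^A\big).$$

Consequently $\operatorname{Div}((\mathbb D_Av)A)=\nabla_l^A\nabla_l^Av$ modulo $S^{-2}$. The operators $\nabla_1^A,\nabla_2^A$ involve only $\partial_1,\partial_2$, while

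$$\nabla_3^A=J\partial_3+c_1\partial_1+c_2\partial_2,\qquad c_i\in S^0.$$

For $Y=aU$, the field $E=\nabla_l^A\nabla_l^Av-\partial_3^2v$ therefore lies in $S^{-1}$, and $E_3=0$. Solve

$$\partial_t^2Z-h^2\partial_3^2\partial_tZ=E,\qquad Z(0)=\partial_tZ(0)=0.$$

Duhamel's formula gives $Z\in S^{-1}$ and $Z_3=0$. Adding $h^2Z$ to $Y$ changes $c_1,c_2$ by elements of $S^{-1}$. It changes $J$ and the other entries of $A$ by elements of $h^2S^{-2}$. Hence for $X^1$ we still have $\nabla_l^A\nabla_l^Av=\partial_3^2v+E$ modulo $S^{-2}$. Since $\partial_tv=h^2(\partial_3^2v+E)$, this proves (4.2).

### 4.2. Boundary layers

Let $x'$ denote the variables along $\partial\mathbb H$. A function $f(h,t,x',z)$, $z\ge0$, is in the *layer class* if $z^mf$ is in the interior class for every $m$. Consider

$$X=X^1+h^2\eta+h\,\Xi|_{z=x_2/h},\qquad q=h^2\big(p+\Pi|_{z=x_2/h}\big).\tag{4.3}$$

Here $\eta$ and $\nabla p$ are in the interior class, and $p|_{\partial\mathbb H}$ is in its analogue on $\partial\mathbb H$. The functions $\Xi,\Pi$ are in the layer class. We require $\eta=\Xi=0$ at $t=0$.

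By (1.3) and (4.2), the residuals have the exact form

$$
\begin{gathered}
\mathcal F=h^2F^{\rm i}+hF^{\rm l},\qquad\det\nabla X-1=\operatorname{div}(G^{\rm cut}+h^2G^{\rm i})+g^{\rm l},\\
(h^2\mathbb D_Av-qI)Ae_2\big|_{\partial\mathbb H}=h^2\beta.
\end{gathered}
$$

The terms $F^{\rm i},G^{\rm i}$ are those obtained with $\Xi=\Pi=0$, and they lie in the interior class. In the remaining terms we substitute $x_2=hz$ in all interior coefficients. This puts $F^{\rm l},g^{\rm l}$ in the layer class. The function $\beta$ is smooth in $(h,t)$ with values in $H^\infty(\partial\mathbb H)$.

**Lemma 7.** *For each $j\ge0$ one can choose (4.3) so that $F^{\rm i},G^{\rm i},F^{\rm l},g^{\rm l},\beta$ are all divisible by $h^j$ in their classes.*

*Proof.* We first compute the layer expressions at $h=0$. Put

$$M_0=\nabla X^0|_{\partial\mathbb H},\qquad\mathbf n_0=M_0^{-T}e_2,\qquad M=M_0+\partial_z\Xi\otimes e_2.$$

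Then $(\operatorname{cof}M)e_2=\mathbf n_0$. Let $\mathcal T(M)=\big(\partial_tM(\operatorname{cof}M)^T+(\operatorname{cof}M)\partial_tM^T\big)\mathbf n_0$. At $h=0$,

$$g^{\rm l}=\mathbf n_0\cdot\partial_z\Xi,\qquad F^{\rm l}=\partial_t^2\Xi+\mathbf n_0\partial_z\Pi-\partial_z\mathcal T(M),\qquad\beta=\big[\mathcal T(M)-(p+\Pi)\mathbf n_0\big]_{z=0}.$$

Call $\Xi$ *tangential* if $\Xi=M_0\zeta$ with $\zeta\perp e_2$. In that case $\det M=1$. With $c=\partial_t\zeta$, one finds

$$\partial_tM\,M^{-1}=\partial_tM_0\,M_0^{-1}+M_0\partial_zc\otimes\mathbf n_0.$$

Since $\partial_t^2M_0=0$, we obtain $g^{\rm l}=0$ and

$$
\begin{aligned}
F^{\rm l}&=M_0(\partial_tc-|\mathbf n_0|^2\partial_z^2c)+2(\partial_tM_0)c+\mathbf n_0\partial_z\Pi,\\
\beta&=\big[\mathcal T(M_0)+|\mathbf n_0|^2M_0\partial_zc-(p+\Pi)\mathbf n_0\big]_{z=0}.
\end{aligned}\tag{4.4}
$$

These expressions are affine in $(c,\Pi,p)$.

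We now argue by induction, keeping $\Xi|_{h=0}$ tangential. For $j=0$, take all correctors equal to zero. Assume the statement for $j$. A subscript $j$ on a residual denotes its current coefficient of $h^j$. We make three corrections, each of which preserves divisibility by $h^j$.

*(i) The layer constraint.* Add $h^j|\mathbf n_0|^{-2}\mathbf n_0\int_z^\infty g_j^{\rm l}$ to $\Xi$. This cancels $g_j^{\rm l}$. The correction vanishes at $t=0$, because $g^{\rm l}$ does. For $j=0$ it is zero.

*(ii) The layer momentum.* Define $\Theta(t,x'):\mathbb R^d\to e_2^\perp$ by $\Theta\mathbf n_0=0$ and $\Theta M_0c=c$ for $c\perp e_2$. Solve

$$\partial_tc-|\mathbf n_0|^2\partial_z^2c+2\Theta(\partial_tM_0)c=-\Theta F_j^{\rm l},\qquad|\mathbf n_0|^2\partial_zc|_{z=0}=-\Theta\beta_j.$$

This is a uniformly parabolic Neumann problem on the half-line, with $x'$ as a parameter. To avoid corner conditions, extend the coefficients and data smoothly to $t\ge-1$, with data vanishing near $t=-1$. Start from zero at $t=-1$.

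The solution lies in the layer class. To see this, lift the boundary datum and use energy estimates with weights $(1+z)^m$ for the $t$ and $x'$ derivatives. The $z$ derivatives are then recovered from the equation.

Add $h^jM_0\int_0^tc$ to $\Xi$. Since (4.4) is affine, its linear part gives the change of the order-$h^j$ residuals, also when $j=0$. Afterwards $F_j^{\rm l}$ and $\beta_j$ are multiples of $\mathbf n_0$. Cancel $F_j^{\rm l}$ by adding $h^j|\mathbf n_0|^{-2}\int_z^\infty\mathbf n_0\cdot F_j^{\rm l}$ to $\Pi$. The new $\beta_j$ is still a multiple of $\mathbf n_0$.

*(iii) The interior.* Let $A_0=\operatorname{cof}\nabla(x+tbU)$. We solve

$$
\begin{gathered}
\partial_t^2\eta_j+A_0\nabla p_j=-F_j^{\rm i},\qquad\operatorname{div}(A_0^T\eta_j+G_j^{\rm i})=0,\\
p_j|_{\partial\mathbb H}=|\mathbf n_0|^{-2}\mathbf n_0\cdot\beta_j,\qquad\eta_j(0)=0.
\end{gathered}
$$

Put $W=A_0^T\eta_j+G_j^{\rm i}$, and let $p'$ be $p_j$ minus a lift of its boundary value. The first equation becomes

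$$\partial_t^2W+A_0^TA_0\nabla p'=C_1\partial_tW+C_2W+f.$$

Here $C_1,C_2$ are matrices bounded with all derivatives, and $f$ is in the interior class.

For a field $\psi$, define $\mathbb P(t)\psi=\psi-A_0^TA_0\nabla\phi$, where $\phi\in\dot H_0^1(\mathbb H)$ makes the result divergence free. By Lax–Milgram and (3.1), $\mathbb P(t)$ is bounded on every $H^m$ and smooth in $t$. Solve the linear ordinary differential equation

$$\partial_t^2W=\mathbb P(t)(C_1\partial_tW+C_2W+f),\qquad W(0)=G_j^{\rm i}(0),\quad\partial_tW(0)=0.$$

We have $\operatorname{div}G_j^{\rm i}(0)=0$, because $X^1+h^2\eta=\mathrm{id}$ at $t=0$. Hence $\operatorname{div}W=0$ for all $t$, and we obtain $(\eta_j,p_j)$.

Add $h^j(\eta_j,p_j)$ to $(\eta,p)$. Update $G^{\rm i}$ by (1.3), and subtract from it the divergence-free field $h^jW$. This cancels $F_j^{\rm i}$, $G_j^{\rm i}$ and $\beta_j$. It changes $F^{\rm l}$ and $g^{\rm l}$ only by $O(h^{j+1})$. The induction is complete. ∎

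### 4.3. Proof of Proposition 6

Take $j=3$, $h=h_n$ and $\lambda=h^{-10}$. Set

$$x+\hat Y(t,x)=h^{-1}X(t,hx),\qquad\hat q(t,x)=h^{-2}q(t,hx).$$

The viscosity is now $1$, and the $O_C(1)$ bounds follow from (4.3). The momentum residual, the constraint potential and the boundary residual are, respectively,

$$hF^{\rm i}+F^{\rm l},\qquad h^{-1}G^{\rm cut}+hG^{\rm i}-e_2\int_z^\infty g^{\rm l},\qquad-\beta.$$

Interior terms are evaluated at $hx$, which costs at most $h^{-3/2}$ in each $H^m$. Layer and boundary terms are evaluated at $(hx',x_2)$ and $hx'$, which costs at most $h^{-1}$. By Lemma 7 and (4.1), all three expressions are $O_H(h^2)$. The second assertion of the proposition follows from (4.3).

It remains to obtain compact support. For fixed $n$ we have $\hat Y\in C^\infty_tH^\infty$. Multiply $\hat Y$ and $\hat q$ by $\chi(|x|/\rho)$. As $\rho\to\infty$, the changes in $\hat Y$, $\nabla\hat q$ and $\hat q|_{\partial\mathbb H}$ tend to zero in $C_t^\infty H^\infty$. For $\nabla\hat q$ this follows from Hardy's inequality, after subtracting a lift of the trace.

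Choose $\rho$ so that the changes are at most $h_n^n$ in $C^n_tH^n$. All the properties already proved persist. The new potential $G$, given by (1.3), has compactly supported divergence. Let $\chi_1=\chi(|x|/\rho')$ equal $1$ on that support, and put

$$\hat G=\chi_1G+e_2\int_{x_2}^\infty\nabla\chi_1\cdot G.$$

This field has compact support and the same divergence as $G$. It is $O_H(h_n^2)$ by Hardy's inequality, since $x_2\nabla\chi_1$ is bounded. ∎

## 5. Proof of Theorem 1

### 5.1. Placing the flow in the domain

Choose coordinates in which $\Omega=\{x_2>\omega(x')\}$ near $0$, with $\omega(0)=0$ and $\nabla\omega(0)=0$. The maps

$$\Phi(x)=x+\ell^{-1}\omega(\ell x')e_2$$

preserve volume and converge to the identity in $C^\infty_{\rm loc}$ as $\ell\to0$. On any fixed ball they map $\mathbb H$ to $D$ once $\ell$ is small.

Fix $n$, and let $B(0,\rho_n)$ contain the supports in Proposition 6. Put $u_\ell(x)=\ell u_*(\ell x)$ and define on $D$

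$$X_n=x+\hat Y_n\circ\Phi^{-1}+tu_\ell,\qquad q_n=\hat q_n\circ\Phi^{-1}.$$

Compactly supported terms are extended by zero.

Let $\Psi(Y)=\int_0^1\operatorname{cof}(I+\theta\nabla Y)^TY\,d\theta$. By (1.3), the compactly supported field $W=\hat G_n-\Psi(\hat Y_n)$ is divergence free. Therefore

$$G_n=\Psi(X_n-x)-tu_\ell+(\nabla\Phi\,W)\circ\Phi^{-1}$$

satisfies $\operatorname{div}G_n=\det\nabla X_n-1$.

Let $\ell\to0$ with $n$ fixed. In $B(0,\rho_n+1)$, the pullbacks by $\Phi$ of $G_n$ and of the residuals of the full system converge smoothly to their half-space counterparts. This is because $u_\ell$ and the rescaled elastic and capillary coefficients tend to zero.

Outside this ball, $G_n=O_C(\ell^3)$ and $\mathcal F,\mathcal B=O_C(\ell^2)$. Indeed, $\nabla u_\ell$ and the elastic coefficient are $O(\ell^2)$, while the curvature and the capillary coefficient are each $O(\ell)$. Since $|D|+|\Gamma|\lesssim\ell^{-3}$, this region contributes $O_H(\ell^{1/2})$.

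Choose $\ell_n$ so small that all these errors are at most $h_n^n$ in $C_t^nH^n$, and that

$$\ell_n/h_n\to0,\qquad\ell_n\rho_n\to0,\qquad\ell_n^{d/r-1}h_n^{-1}(\rho_n+3)^{d/r}\to0.\tag{5.1}$$

The last condition can be met because $r<d$. Then $(X_n,q_n)$ is an approximate solution of accuracy $h_n^2$.

### 5.2. Making the initial velocity compatible

Subtract $t\,\partial_tG_n(0)$ from $X_n$. This correction is $O_H(h_n^2)$ and is supported in $B(0,\rho_n+1)$. It makes the initial velocity divergence free.

Let $\beta_0$ be the tangential part of the resulting $\mathcal B(0)$. It is $O_H(h_n^2)$, and it is supported in the same ball because $u_*$ is compatible. Let $\varrho$ be the signed distance to $\Gamma$, with $\nabla\varrho=N$, and extend $\beta_0$ constantly along normals. Put

$$w_0=\operatorname{Div}\Big(\tfrac12\varrho^2\chi(|\varrho|)\,(\beta_0\otimes N-N\otimes\beta_0)\Big).\tag{5.2}$$

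By antisymmetry, $\operatorname{div}w_0=0$. Since $w_0=\varrho\beta_0+O(\varrho^2)$, we have $(\mathbb D_Iw_0)N=\beta_0$ on $\Gamma$. Subtracting $tw_0=O_H(h_n^2)$ from $X_n$ therefore makes the initial velocity compatible.

This velocity differs from $u_\ell$ by a field of size $O(h_n^{-1})$, supported in $B(0,\rho_n+3)$. In the original variables it defines $u_0$. By (5.1), the support and $L^r$ conditions of Theorem 1 hold for large $n$.

Proposition 4 gives an exact solution $X$, and hence property 1 with $T=2\ell_n^2$. It also gives

$$\|X-X_n\|_{C_tC^2_x}+\|\partial_t(X-X_n)\|_{C_tC^1_x}\lesssim h_n^2.\tag{5.3}$$

### 5.3. The first contact

On $\Omega_n=(h_n/\ell_n)\Omega$ define $\mathcal X_n(t,x)=h_nX(t,x/h_n)$. This rescaling costs a factor $h_n^{-1}$ in second derivatives, which (5.3) allows. Proposition 6 therefore gives three facts.

- The displacement $\mathcal X_n-x$ is uniformly bounded.
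- Parametrize $\partial\Omega_n$ locally as a graph over $\partial\mathbb H$. Then $\mathcal X_n\to X^0$ locally uniformly on the boundary, together with two tangential derivatives. Also $\partial_t\mathcal X_n\to\partial_tX^0$ there.
- The tangential gradient of $\mathcal X_n-x$ on $\partial\Omega_n$ is uniformly small when both $|x|$ and $n$ are large.

By Lemma 3, for $t$ near $1$ the boundary near $\pm e_1$ is mapped to graphs $f_n^\pm$ over a fixed small disc (an interval if $d=2$). For large $n$, the gap $f_n^+-f_n^-$ is uniformly convex and has time derivative at most $-1$. Its minimum thus crosses zero at a unique time $t_n\to1$, at a unique interior point of the disc. The fluid lies on the sides $x_1>f_n^+$ and $x_1<f_n^-$, so it overlaps immediately after $t_n$.

We must exclude every other contact up to time $t_n$. The maps $\mathcal X_n(t)$ form a continuous family of $C^1$ immersions of a compact manifold with boundary. Hence there is a first time $t_n'\in(0,t_n]$ at which injectivity on $\overline{\Omega_n}$ fails. Let $x_n\ne\tilde x_n$ be any two points with the same image at that time.

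Both points lie on the boundary, and their image normals are opposite. Otherwise, small disjoint neighbourhoods of them would contain interior points with a common image. By the inverse function theorem, such a coincidence would persist at slightly earlier times.

The bounded displacement gives $|x_n-\tilde x_n|\le C$. Since $h_n/\ell_n\to\infty$, the normals of $\partial\Omega_n$ at these two points differ by $o(1)$. If the points escaped to infinity along a subsequence, the third fact would make their image normals differ by $o(1)$ too. This is impossible, so the points stay bounded.

Any subsequential limit is a pair of points of $\partial\mathbb H$ with the same image under some $X^0(t)$, $t\le1$. Their image normals are opposite, so the two points are distinct. By Lemma 3, $t=1$ and the points are $\pm e_1$.

For large $n$, every coincidence at time $t_n'$ thus occurs between the two graphs above. Hence $t_n'=t_n$ and the contact pair is unique. In the original variables, $T_*=\ell_n^2t_n$ and the contact point lies within $O(\ell_n/h_n)$ of $x_0$. This proves properties 2–4.

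Finally, let $\mathcal U_n$ be the set of compatible velocities whose rescaled $H^n(D)$ distance from the constructed one is less than $h_n^2$. Any sequence of elements of $\mathcal U_n$ is obtained by adding $t\,O_H(h_n^2)$ to $X_n$, so the whole argument applies to it. If infinitely many $\mathcal U_n$ contained a velocity violating one of properties 1–4, we would have a contradiction. Thus all of $\mathcal U_n$ has these properties for large $n$. ∎

**Proof of Corollary 2.** It suffices to treat $r>1$, or to note that smooth divergence-free fields are dense among divergence-free $L^r$ fields on a bounded smooth domain for every $1\le r<\infty$. Given such a smooth field, let $\beta_0$ be its tangential boundary stress, including the elastic part. Subtract the field (5.2), with $\chi(|\varrho|/\delta)$ in place of $\chi(|\varrho|)$. The result is compatible, and the correction is $O(\delta)$ in $L^\infty$. So compatible velocities are dense, and Theorem 1 applies to each of them. ∎
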